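\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Rs}{\mathscr{R}}
\newcommand{\Ps}{\mathscr{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bpsi}{\overline{\psi}}
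\newcommand{\tPi}{\widetilde{\Pi}}
\newcommand{\half}{\tfrac12}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Periods, gamma factors and reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi_1,\pi_2$ be unitary automorphic representations of $\PGL_2$ over a number field. We prove a reciprocity law for the first moment of $L(\frac12,\pi\times\pi_1\times\pi_2)$ with general test functions. At every place the dual test function is given by one explicit kernel, a Barnes integral of local $\gamma$-factors, and this transform is unitary. Nothing is assumed about the ramification, the cuspidality or the twists of $\pi_1$ and $\pi_2$. A particular test function yields a level reciprocity of Zacharias type for every pair of coprime ideals. We determine the kernel more generally for $\GL_{2n}\times\GL_n$, where it is an integral over the tempered dual of $\GL_{n-1}$.
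\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A spectral reciprocity formula equates two differently weighted moments of $L$-functions. For $L$-functions of degree $8$ averaged over $\GL_2$, the subject begins with the work of Kuznetsov and Motohashi on the fourth moment \cite{Mo}. Blomer, Li and Miller \cite{BLM} found an archimedean formula for a self-dual cusp form of level one on $\GL_4$ over $\mathbb Q$. Formulae that exchange a level with the index of a Hecke eigenvalue are due to Blomer and Khan \cite{BK} and to Andersen and K{\i}ral \cite{AK}. Zacharias \cite{Za1} extended the latter to the triple product $L(\frac12,\pi\times\pi_1\times\pi_2)$ over a number field. In his theorem the two ideals are squarefree, $\pi_1$ and $\pi_2$ are unramified at all finite places, $\pi_1$ is cuspidal, and $\pi_2$ is not a quadratic twist of $\pi_1$. The period method was then carried to other moments and more general levels \cite{Za2,Nu,Mi2,HY,Ya1,Ya2}, and to higher rank \cite{JN,Mi1}.

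In that method both weights are manufactured from test vectors, and it is hard to say what one of them is when the other is given. Blomer, Jana and Nelson \cite[\S1.3]{BJN1} point to this as an obstacle in the triple product problem. They later computed the transform in formulae of Motohashi type, assuming that one of the fixed local representations is a principal series \cite{BJN2}. Jana and Nunes \cite[\S1.6]{JN} ask for the transform in higher rank. The purpose of this paper is to compute the transform in the reciprocity for triple products, at all places and for all local types.

Let $F$ be a number field and let $\pi_1,\pi_2$ be unitary automorphic representations of $\PGL_2(\A_F)$, cuspidal or Eisenstein. Let $S$ be a finite set of places containing the archimedean and the ramified ones. We prove an exact identity of the shape
\begin{equation}\label{intro1}
\sum_{\pi}\frac{L^S(\frac12,\pi\times\pi_1\times\pi_2)}{L^S(1,\pi,\Ad)}\prod_{v\in S}h_v(\pi_v)
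\ \rightsquigarrow\
\sum_{\pi}\frac{L^S(\frac12,\pi\times\pi_1\times\pi_2)}{L^S(1,\pi,\Ad)}\prod_{v\in S}\check h_v(\pi_v).
\end{equation}
Here $h_v$ may be the Bessel transform of any smooth compactly supported function, as in the Kuznetsov formula. For small $t>0$ the dual weight is
\begin{equation}\label{intro2}
\check h_v(\sigma)=\int h_v(\pi)K_v(\pi,\sigma)\,d\pi,\qquad
K_v(\pi,\sigma)=\int_{\widehat{F_v^\times}}\frac{\gamma(\frac12+t,\pi_{1,v}\times\pi_{2,v}\times\chi)}{\gamma(t,\pi\times\chi)\,\gamma(t,\sigma\times\chi)}\,d\chi ,
\end{equation}
where $d\pi$ is the Plancherel measure of $\PGL_2(F_v)$. The precise statement, including the continuous spectrum and the polar terms, is Theorem \ref{main}.

We do not use the triple product period. We work with the representation $\Pi=\pi_1\boxtimes\pi_2$ of $\GL_4$ constructed by Ramakrishnan \cite{Ra}. The computation is the same for a representation $\Pi$ of $\GL_{2n}$ and a moment over $\GL_n$, so we carry it out for all $n\geqslant2$. The character $\chi$ in \eqref{intro2} is then replaced by a tempered representation of $\GL_{n-1}$.

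\subsection{Some remarks}

\noindent 1) The transform of a Hecke eigenvalue $\lambda_\pi(\q)$ is supported on conductors dividing $\q$, and on newforms it is essentially a root number. This gives Corollary \ref{levels}. For $\Pi=\pi_1\boxtimes\pi_2$ it has the shape of \cite[Theorem 3.3]{Za1}, with the same weights on newforms and without the four hypotheses recalled above. In this case $h\mapsto\check h$ is an involution, so that $h+\check h$ is a weight common to both sides. We do not identify the particular non-negative archimedean weight of \cite{Za1} among ours.

\smallskip
\noindent 2) One may prescribe a supercuspidal component $\pi_v\simeq\pi_0$ on the left of \eqref{intro1}. The weight on the right is then $K_v(\pi_0,\cdot)$ times the formal degree of $\pi_0$. This holds even if $\pi_{1,v}$ and $\pi_{2,v}$ are both supercuspidal.

\smallskip
\noindent 3) Over $\mathbb R$, \eqref{intro2} is a Barnes integral of the type found in \cite{BLM} for the moment twisted by parity. Integrals of $\gamma$-factors also describe the tetrahedral symbol of Venkatesh and Wang \cite{VW}. The form of the kernel for $n\geqslant3$ was suggested to us by the overlaps of separated eigenfunctions of spin chains \cite{DeM}. The exchange of roots used below comes from \cite{JS} and \cite[\S7.1]{GRS}.

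\smallskip
\noindent 4) The local theorem is complete in every rank, and the global one is complete for $n=2$. If $n\geqslant3$ and $\Pi$ has a constituent of degree less than $n$, we have not computed the polar terms. In that case we prove the global identity only for test functions designed to remove them.

\section{Automorphic Preliminaries}

\subsection{Notations and conventions}
Throughout, $n\geqslant2$ and $m=n-1$. Write $\A$ for the adeles of $F$, $G_l=\GL_l$, $N_l$ for the upper unipotent subgroup, and $[H]=H(F)\backslash H(\A)$. A fixed nontrivial character $\psi$ of $\A/F$ defines the usual generic character of $N_l$. Let $w_l$ be the antidiagonal permutation matrix. Put $g^\sharp=w_l\,{}^tg^{-1}w_l$, and $W^\sharp(g)=W(g^\sharp)$ for a function $W$.

The letter $k$ denotes a completion of $F$. Additive measures are self-dual, and $G_l(k)$ carries $dg=|\det g|^{-l}\prod dg_{ij}$. Local representations are smooth, and of Casselman--Wallach type if $k$ is archimedean. All functionals are continuous. We write $\omega_\pi$ for the central character and $C(\pi)$ for the analytic conductor. Every construction made with $\psi$ will also be used with $\bpsi$. Unless indicated, $\gamma$-factors refer to $\psi$.

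\subsection{Invariant pairing and Bessel transform}\label{secBessel}
Let $\pi$ be a generic unitary irreducible representation of $G_l(k)$. The pairing
\[
[W,W']=\int_{N_{l-1}\backslash G_{l-1}}(WW')(\diag(x,1))\,dx,\qquad W\in\W(\widetilde\pi,\psi),\ W'\in\W(\pi,\bpsi),
\]
is invariant \cite{Be,Ba}. The functions $x\mapsto W'(\diag(x,1))$ include all smooth $\bpsi$-equivariant functions of compact support modulo $N_{l-1}$ \cite{GK,Ja2}. The map $W'\mapsto\overline{W'^\sharp}$ is an antilinear involution which multiplies the norm by a constant, so it is an isometry. Hence $[W^\sharp,W'^\sharp]=[W,W']$, and in the preceding statements $\diag(x,1)$ may be replaced by $\diag(1,x)$.

Let $\Cc_l$ be the Harish-Chandra Schwartz space of $\psi$-equivariant functions on $N_l\backslash G_l$, and let $\T_l$ be the tempered dual of $G_l$. For $\Phi\in\Cc_l$ and $\pi\in\T_l$ define $\Phi_\pi\in\W(\widetilde\pi,\psi)$ and the Bessel transform $J_\pi(\Phi)$ by
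\[
[\Phi_\pi,W']=\int_{N_l\backslash G_l}\Phi W'\quad\text{for all }W'\in\W(\pi,\bpsi),\qquad J_\pi(\Phi)=\Phi_\pi(1).
\]
Thus $J_{\widetilde\pi}(\Phi^\sharp)=J_\pi(\Phi)$. The Whittaker--Plancherel theorem (\cite[Chapter 15]{Wa}, \cite{De}; see also \cite[\S2.14]{BP}) states that
\begin{equation}\label{WP}
\Phi=\int_{\T_l}\Phi_\pi\,d\pi
\end{equation}
for a suitably normalized Plancherel measure $d\pi$. The integral converges absolutely in the space of tempered Whittaker functions, and $\pi\mapsto J_\pi(\Phi)$ is continuous and rapidly decreasing, with bounds that are continuous in $\Phi$. If $k$ is $p$-adic, this function has compact support. We write $d\pi=d_\omega\pi\,d\omega$, where $d\omega$ is dual to $d^\times y=dy/|y|$ and $d_\omega\pi$ is a measure on the set $\T_l(\omega)$ of representations with central character $\omega$.

\subsection{Integral representations and test functions}
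Let $\Sigma$ be a generic unitary irreducible representation of $G_{l+l'}(k)$. It is induced from discrete series twisted by characters $|\cdot|^{\nu_i}$, with $\nu_i$ real and $\theta(\Sigma):=\max|\nu_i|<\frac12$. Let $W\in\W(\Sigma,\psi)$. By the standard asymptotics of Whittaker functions, the function $W(\diag(x,I_{l'}))|\det x|^{s-l'/2}$ lies in $\Cc_l$ for $\Re s>\theta(\Sigma)$ and depends continuously on $W$.

Put $\varrho=\mat{0}{I_{l'}}{I_l}{0}$. Let $\tau\in\T_l$, $W'\in\W(\tau,\bpsi)$ and $\theta(\Sigma)<\Re s<1-\theta(\Sigma)$. After the substitution $x\mapsto w_l\,{}^tx^{-1}$ in the dual integral, the local functional equation \cite[Theorem 2.7]{JPSS}, \cite{Ja1} reads
\begin{multline}\label{FE}
\int_{N_l\backslash G_l}\int W\Big(\diag(I_{l'},x)\varrho\mat{I}{X}{0}{I}\Big)dX\;W'(x)|\det x|^{s-1+l'/2}dx\\
=\omega_\tau(-1)^{l+l'-1}\gamma(s,\Sigma\times\tau)\int_{N_l\backslash G_l}W(\diag(x,I_{l'}))W'(x)|\det x|^{s-l'/2}dx .
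\end{multline}
Here $X$ runs over the $l\times l'$ matrices whose first column is zero.

Now let $\Pi$ be a generic unitary irreducible representation of $G_{2n}(k)$. For $W\in\W(\Pi,\psi)$ and $g\in G_n$ set
\[
g\cdot W=|\det g|^{-m/2}\,\Pi(\diag(g,I_n))W,\qquad \Phi_W(g)=(g\cdot W)(1),\qquad h_W(\pi)=J_\pi(\Phi_W).
\]
The functions $h_W$ on $\T_n$ form the space $\Hc(\Pi)$ of \emph{test functions}. By \S\ref{secBessel} it contains the Bessel transforms of all smooth functions of compact support modulo $N_n$. Conjugating by $\diag(1,-1,1,\dots)$ shows that $\bpsi$ gives the same space. For central $z$ we have $h_{z\cdot W}(\pi)=\omega_\pi(z)^{-1}h_W(\pi)$.

Along a family $\pi=\delta_1|\cdot|^{u_1}\boxplus\dots\boxplus\delta_r|\cdot|^{u_r}$ with discrete series $\delta_i$, the quotient $h_W(\pi)/L(\frac12,\Pi\times\pi)$ extends to an entire function of the $u_i$. Indeed, normalized Rankin--Selberg integrals are entire in families \cite{CPS,Ja1}, and $[\cdot,\cdot]$ is a constant multiple of the pairing of the induced models \cite[Appendix A]{FLO}. This defines the quotient at every generic unitary $\pi$, where it is still computed by the normalized integral. If $\Pi$ and $\psi$ are unramified and $W^0$ is the normalized spherical vector, then $h^0:=h_{W^0}$ is supported on unramified $\pi$, and there
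\begin{equation}\label{basic}
h^0(\pi)=L(\half,\Pi\times\pi)/L(1,\pi\times\widetilde\pi).
\end{equation}

\subsection{Automorphic forms and representations}
An \emph{isobaric} representation of $G_{2n}(\A)$ will be a sum $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ of unitary cuspidal representations, its \emph{constituents}. We realize it by Eisenstein series at $\lambda=0$, after dividing by $\lambda_i-\lambda_j$ for each pair with $\Pi_i\simeq\Pi_j$ (the series vanishes on these hyperplanes \cite{KS}). Every $W\in\otimes_v\W(\Pi_v,\psi_v)$ is then the Whittaker function of a unique form $\varphi_W$.

Let $Q_j$ be the standard parabolic subgroup of type $(j,2n-j)$. The constant term $\varphi_{Q_j}$ vanishes unless $j$ is a sum of degrees of constituents, and its normalized exponents are unitary. Suppose that $a$ is archimedean and diagonal, and that all roots in the unipotent radical of $Q_j$ are $\gg R\geqslant1$ on $a$. Then \cite[\S I.2]{MW}
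\begin{equation}\label{approx}
(\varphi-\varphi_{Q_j})(uag)\ll_A\|a\|^BR^{-A}
\end{equation}
for some $B$ and all $A$, uniformly for $u\in N_{2n}(\A)$ and $g\in G_{2n}(\A)$ in compact sets.

\subsection{The spectral decomposition}\label{secParseval}
Let $f$ be a smooth function on $[G_n]$ with unitary central character. Assume that all its derivatives decay like a large power of the height. Then
\begin{equation}\label{Parseval}
\int_{[N_n]}f\,\bpsi=\int W_{f_\pi}(1)\,d\pi ,
\end{equation}
where $f_\pi$ is the spectral component of $f$. Only generic $\pi$ contribute, and the integral converges absolutely, with a bound by a Sobolev norm of $f$. To see this, write $f$ as a sum of convolutions of its derivatives with fixed, highly differentiable functions of compact support. The left side becomes a sum of inner products with compactly supported Poincar\'e series, to which Langlands' Parseval formula \cite{MW} applies.

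Let $S$ be a finite set of places containing the archimedean ones and those where $\psi$ ramifies. Let $\pi$ be generic, cuspidal or Eisenstein. The squared norm of a pure tensor in $\pi$, normalized spherical outside $S$, equals
\begin{equation}\label{norm}
c\,L^{S,*}(1,\pi\times\widetilde\pi)\prod_{v\in S}[\overline{W'_v},W'_v].
\end{equation}
The star denotes the leading Laurent coefficient, and $c>0$ depends on $\pi$ only through its Levi subgroup \cite[\S2]{FLO}. From now on we absorb $c^{-1}$ in $d\pi$, and we scale the Haar measure so that each cuspidal $\pi$ has mass $1$.

Let $\Pi$ be isobaric and let $\omega$ be a unitary Hecke character, both unramified outside $S$. For $h=(h_v)_{v\in S}$ with $h_v\in\Hc(\Pi_v)$ put
\[
I(s,\pi)=\frac{L^S(s,\Pi\times\pi)}{L^{S,*}(1,\pi\times\widetilde\pi)}\prod_{v\in S}h_v(\pi_v\otimes|\cdot|^{s-1/2}),\qquad M(s)=\int I(s,\pi)\,d\pi .
\]
The integral runs over the generic spectrum of $G_n$ with central character $\omega$, unramified outside $S$. As a function of $s$, $I(s,\pi)$ is the completed $L$-function $\Lambda(s,\Pi\times\pi)$ times an entire function. The moment that we study is
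\begin{equation}\label{moment}
\M(\Pi,\omega,h)=M(\half).
\end{equation}

\section{Periods}

\subsection{Exchange of roots}\label{secRoots}
Let $C\subset G_{2n}$ be a unipotent $F$-subgroup with a character $\psi$ of $[C]$. Let $X,Y:\mathbb G_a^r\to G_{2n}$ be subgroups which normalize $C$ and fix $\psi$. Assume that $Y(b)X(a)=c\,X(a)Y(b)$ with $c\in C$ and $\psi(c)=\psi(a\cdot b)$. Extend $\psi$ trivially to $CX$ and $CY$. We write $gW$ for $\Pi(g)W$. The following lemma is standard.

\begin{lemma}\label{exchange}
a) Let $\lambda$ be a $(CX,\psi)$-equivariant functional on $\Pi_v$, possibly with values in a Fr\'echet space. Then $\lambda(Y(b)W)$ decreases rapidly in $b$. The formulae
\[
\lambda'(W)=\int\lambda(Y(b)W)\,db,\qquad\lambda(W)=\int\lambda'(X(a)W)\,da
\]
are inverse bijections between such $\lambda$ and the $(CY,\psi)$-equivariant $\lambda'$. Given either one of $W,W'$, the other can be chosen so that $\lambda(W)=\lambda'(W')$ for all $\lambda$. For spherical $W$ and unramified $\psi$ one can take $W'=W$.

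b) If two pure tensors $W,W'$ are so related at every place, then $\int_{[CX]}\varphi_W\bpsi=\int_{[CY]}\varphi_{W'}\bpsi$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{heis}
\lambda(Y(b)X(a)W)=\psi(a\cdot b)\,\lambda(Y(b)W).
\end{equation}
By Dixmier--Malliavin \cite{DM}, any $W'$ is a finite sum of vectors $\int\xi(a)X(a)W_1\,da$ with $\xi\in C_c^\infty$. For such a vector $\lambda(Y(b)W')=\widehat\xi(b)\lambda(Y(b)W_1)$. This gives the rapid decay, and shows that $W=\int\widehat\xi(b)Y(b)W_1\,db$ is related to $W'$. The functional $\lambda'$ is continuous by Banach--Steinhaus. The roles of $X$ and $Y$ are symmetric, and Fourier inversion in \eqref{heis} finishes a).

For b), let $\varphi_C$ and $\varphi_{CX}$ be the Fourier coefficients of $\varphi$ along $C$ and $CX$. Expansion along $[X]$ gives $\varphi_C(g)=\sum_{b\in F^r}\varphi_{CX}(Y(b)g)$. The coefficient along $CY$ is therefore $\int_{\A^r}\varphi_{CX}(Y(b))\,db$. Now repeat the computation of a) with an adelic $\xi$.
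\end{proof}

We need to exchange many roots, and in different orders. Let $l+l'=2n$ and denote the basis by $e_1,\dots,e_l,f_1,\dots,f_{l'}$. Write $(e,f)$ for the root subgroup whose entry is in row $e$ and column $f$. A \emph{cell} is a pair $c=(i,j)$ with $1\leqslant i\leqslant l$ and $2\leqslant j\leqslant l'$. We attach to it
\[
X_c=(e_i,f_j),\qquad Y_c=(f_{j-1},e_i).
\]
Order the cells by declaring that $(i+1,j)$, $(i,j-1)$ and $(i-1,j-1)$ precede $(i,j)$. A \emph{staircase} is a set $D$ of cells that contains the predecessors of its elements. Let $V_D$ be generated by $N_l\times N_{l'}$, the $X_c$ with $c\notin D$, and the $Y_c$ with $c\in D$.

If $(i,j)\notin D$ and $(i',j+1)\in D$, then $i'\geqslant i+2$. If $(i,j)\in D$ and $(i,j')\notin D$, then $j'\geqslant j+1$. It follows that the roots listed form a closed set, in which no simple root of $N_l\times N_{l'}$ is a sum of two others. So $V_D$ is unipotent, and the generic character of $N_l\times N_{l'}$ extends to a character $\psi$ of $V_D$ that is trivial on the $X_c$ and $Y_c$.

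If $D$ and $D'=D\cup\{c\}$ are staircases, then $V_D\cap V_{D'}$ has codimension one in both groups and is therefore normal in both. The commutator of $Y_c$ and $X_c$ is $(f_{j-1},f_j)$, so Lemma \ref{exchange} applies. Adding one cell at a time, we transport a $(V_\emptyset,\psi)$-equivariant functional $\lambda$ to a $(V_D,\psi)$-equivariant functional $\lambda_D$.

\begin{lemma}\label{order}
Let $D\subset D'$ be staircases such that no two cells of $B=D'\setminus D$ share a row or a column. With $X(a)=\prod_{c\in B}X_c(a_c)$ and $Y(b)=\prod_{c\in B}Y_c(b_c)$ we have
\begin{equation}\label{heis2}
\lambda_D(Y(b)X(a)W)=\psi\Big(\sum_{c\in B}a_c\big(b_c-b_{c+(1,1)}\big)\Big)\lambda_D(Y(b)W),
\end{equation}
where $b_c=0$ for $c\notin B$. The integral $\lambda_{D'}(W)=\int\lambda_D(Y(b)W)\,db$ converges absolutely. Moreover, $\lambda_D$ does not depend on the order in which the cells are added.
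\end{lemma}

\begin{proof}
If $\mathsf x,\mathsf y$ are the off-diagonal blocks of $X(a),Y(b)$, then
\[
Y(b)X(a)Y(b)^{-1}=\begin{pmatrix}I-\mathsf{xy}&\mathsf x\\-\mathsf{yxy}&I+\mathsf{yx}\end{pmatrix}.
\]
The row and column indices of the cells of $B$ increase together. Hence this matrix lies in $V_D$, and $\psi$ takes on it the value shown in \eqref{heis2}. The pairing in \eqref{heis2} is perfect, so rapid decay in $b$ follows as in Lemma \ref{exchange}. In particular, two consecutive incomparable cells can be interchanged by Fubini's theorem. Any two admissible orders are connected by such interchanges.
\end{proof}

One variant will be needed. Suppose that $D$ is a union of columns, and omit $N_l$ from $V_D$. The resulting group and its character are normalized by $G_l$. Lemma \ref{exchange} applies to these groups with $r=l$, one column at a time.

\subsection{A symmetric map}\label{secSym}
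Take $l=l'=n$. Let $V=V_\emptyset$ and $U=V_{\{i\geqslant j\}}$, and write $\lambda_U$ for the transport to $U$. The group $U$ consists of the matrices $u$ such that all four $n\times n$ blocks of $u-I$ are strictly upper triangular. It is stable under $\sharp$, which changes $\psi$ into $\bpsi$.

Let $\lambda$ be $(V,\psi)$-equivariant on $\W(\Pi_v,\psi)$ and let $\check\lambda$ be $(V,\bpsi)$-equivariant on $\W(\tPi_v,\bpsi)$. We say that they \emph{match} if
\[
\lambda_U(W)=\check\lambda_U(W^\sharp)\quad\text{for all }W.
\]
Matching is a bijection. By Lemma \ref{exchange}, each $W$ has a \emph{dual vector} $\check W\in\W(\tPi_v,\bpsi)$ such that $\lambda(W)=\check\lambda(\check W)$ for all matching pairs. Then $W$ is a dual vector of $\check W$, and the normalized spherical vectors are dual to each other when $\psi$ is unramified. The functional $W\mapsto h_W(\pi)$ is $V$-equivariant, so $h_{\check W}$ does not depend on the choice of $\check W$.

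The element $a=\diag(zI_n,I_n)$ normalizes every $V_D$. We have $(\lambda\circ a)_U=|z|^{nm/2}\lambda_U\circ a$ and $a^\sharp=z^{-1}a$. Therefore
\begin{equation}\label{torus}
\omega_\Pi(z)\,z\cdot\check W\ \text{ is a dual vector of }\ z\cdot W.
\end{equation}

Globally we consider the period $\Ps(W)=\int_{[V]}\varphi_W\bpsi$, realizing $\tPi$ on the forms $\varphi^\sharp$. Clearly $\int_{[U]}\varphi\,\bpsi=\int_{[U]}\varphi^\sharp\psi$. Lemma \ref{exchange} b) and \eqref{torus} then give the symmetry
\begin{equation}\label{symmetry}
\Ps(z\cdot W)=\omega_\Pi(z)\,\Ps(z\cdot\check W),\qquad z\in\A^\times .
\end{equation}

\subsection{Behaviour in the cusps}
Write $V=N_n\ltimes V'$, where $V'$ is the unipotent radical of type $(n+1,1,\dots,1)$. Put
\[
P_W(g)=\int_{[V']}\varphi_{g\cdot W}\,\bpsi,\qquad g\in[G_n].
\]
Exchange all the columns, as at the end of \S\ref{secRoots}, and then apply the inverse transpose followed by conjugation by $\diag(I_n,w_n)$. Each of the $m$ columns contributes a Jacobian $|\det g|$. We obtain a vector $W^*$ of $\tPi$, spherical wherever $W$ is spherical and $\psi$ is unramified, such that
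\begin{equation}\label{star}
P_W(g)=P_{W^*}({}^tg^{-1}).
\end{equation}
We call $W$ \emph{$+$cuspidal} if $(\varphi_{g\cdot W})_{Q_j}$ vanishes on $N_{2n}(\A)$ for all $g\in G_n(\A)$ and $1\leqslant j\leqslant n$. We call it \emph{$-$cuspidal} if \eqref{star} holds with a $+$cuspidal $W^*$.

\begin{lemma}\label{decay}
Let $g$ lie in a Siegel set of $G_n$, with diagonal part $a=(a_1\gg\dots\gg a_n)$. If $W$ is $+$cuspidal, then
\[
P_W(g)=\sum_{\gamma\in N_n(F)\backslash G_n(F)}\Phi_W(\gamma g),\qquad P_W(g)\ll_A\|a\|^B\max(1,a_1)^{-A}
\]
for some $B$ and all $A$. If $W$ is $-$cuspidal, the bound holds with $a_n^{-1}$ in place of $a_1$. The same bounds hold for the derivatives. In particular $P_W$ is a Schwartz function if $W$ has both properties.
\end{lemma}

\begin{proof}
Expand successively along the columns $n+1,n,\dots,2$. The zeroth term at column $j+1$ is an integral of $(\varphi_{\gamma g\cdot W})_{Q_j}$ over a subgroup of $N_{2n}$, so it vanishes. This gives the series.

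Put $a_i'=\max(1,a_i)$ and $a'_{n+1}=1$. For some $j\leqslant n$ we have $a'_j/a'_{j+1}\geqslant(a_1')^{1/n}$. If $a_1>1$, all roots in the unipotent radical of $Q_j$ are then $\gg a_1^{1/n}$ on $\diag(a,I_n)$, and \eqref{approx} gives the bound. The $-$cuspidal case follows from \eqref{star}. Both properties are preserved by differentiation along $G_n$.
\end{proof}

There are two ways to produce such vectors. First fix an archimedean idele $z_0$ with $|z_0|\neq1$. Under the dot action it has finitely many generalized eigenvalues on the constant terms along $Q_n$, all of modulus $|z_0|^{n^2/2-nm/2}=|z_0|^{n/2}$. So there is a polynomial $Q$, with roots of modulus $|z_0|^{\pm n/2}$, such that $Q(z_0)\cdot W$ satisfies the conditions with $j=n$ for both signs.

Second, let $v$ be a finite place where $\Pi$ and $\psi$ are unramified, and put $e=(2n)!$. Let $T^\pm$ be the spherical Hecke operators of $G_n(F_v)$ whose dot action multiplies $h_W(\pi)$ by
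\[
b_v^+(\pi)=L_v(\half,\Pi\times\pi)^{-e},\qquad b_v^-(\pi)=L_v(\half,\tPi\times\widetilde\pi)^{-e}.
\]

\begin{lemma}\label{hecke}
If $W_v$ is spherical, then $T^\pm\cdot W$ is $\pm$cuspidal.
\end{lemma}

\begin{proof}
The constant term along $Q_j$ factors through the Jacquet module of $\Pi_v$, which has length at most $e$. On each of its subquotients, $G_j$ acts by $|\det|^{(2n-j)/2}$ times a subquotient of a principal series formed with $j$ Satake parameters of $\Pi_v$. Pass to the dot action and to normalized induction from $G_j\times G_{n-j}$ to $G_n$. The exponent becomes $\frac12\big((2n-j)-m-(n-j)\big)=\frac12$. This is a zero of $L_v(\frac12,\Pi\times\pi)^{-1}$, so $T^+$ annihilates the spherical vectors of the induced module. The assertion for $T^-$ follows by applying this to $W^*$.
\end{proof}

\subsection{Applying the Parseval formula}
Let $W=\otimes W_v$ be normalized spherical outside $S$, and let $h_v=h_{W_v}$. Put
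\[
Z(s,W)=\int_{F^\times\backslash\A^\times}\Ps(z\cdot W)\,\omega(z)|z|^{n(s-1/2)}\,d^\times z .
\]
By \eqref{approx} and \eqref{star}, this converges for all $s$ when $W$ is replaced by $Q(z_0)\cdot W$. In general we define
\[
Z(s,W)=Z(s,Q(z_0)\cdot W)\big/Q\big(\omega(z_0)^{-1}|z_0|^{-n(s-1/2)}\big).
\]
This does not depend on $Q$, and it is holomorphic off the lines $\Re s=0,1$.

For $n=2$ we also need the polar term. Write the continuous part of $M(s)$ as $\sum_{\mu_0}\int_{\Re u=0}E(s,\mu_0|\cdot|^u)\frac{du}{2\pi i}$, where $\mu_0$ runs over the unitary Hecke characters modulo $|\cdot|^{i\mathbb R}$. Here $E(s,\mu)$ is a fixed constant times $I(s,\mu\boxplus\omega\mu^{-1})$, continued meromorphically in $\mu$. For $j=0,1$ set
\begin{equation}\label{polar}
R_j(s)=2\sum_\chi\Res_{u=j-s}E(s,\chi^{-1}|\cdot|^u),\qquad\Rs(\Pi,\omega,h)=\lim_{s\to1/2}\big(R_1(s)-R_0(s)\big),
\end{equation}
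where $\chi$ runs over the distinct constituents of $\Pi$ of degree one.

\begin{proposition}\label{expansion}
a) Suppose that every constituent of $\Pi$ has degree at least $n$, or that $W_v=T^+T^-\cdot W^0$ at some $v\in S$. Then $Z(\frac12,W)=\M(\Pi,\omega,h)$.

b) If $n=2$ and $\Pi$ is arbitrary, the limit in \eqref{polar} exists and $Z(\frac12,W)=(\M+\Rs)(\Pi,\omega,h)$.

In both cases the moment converges absolutely.
\end{proposition}

\begin{proof}
Suppose first that $W$ is cuspidal for both signs. By Lemma \ref{decay} we can apply \eqref{Parseval} to
\[
f_s(g)=\int_{F^\times\backslash\A^\times}P_W(zg)|\det zg|^{s-1/2}\omega(z)\,d^\times z .
\]
The left side of \eqref{Parseval} is $Z(s,W)$. For large $\Re s$, the integral of $f_s$ against a form in $\pi$ unfolds to a product of local Rankin--Selberg integrals. Together with \eqref{norm}, this shows that the component along $\widetilde\pi$ contributes $I(s,\pi)$. By analytic continuation this is true for all $s$, and so $Z(s,W)=M(s)$.

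Under the second hypothesis of a) we conclude by Lemma \ref{hecke}. Under the first, $Q(z_0)\cdot W$ is cuspidal for both signs, and passing to this vector multiplies $Z(\frac12,W)$ and $M(\frac12)$ by the same nonzero number.

For b), add to $S$ an unramified place $v$ with $W_v=W^0$. By \eqref{basic} this changes nothing. We treat simultaneously all the images of $W$ under the spherical Hecke algebra of $G_2(F_v)$. Put $b^\pm(s,\pi)=b_v^\pm(\pi_v\otimes|\cdot|^{s-1/2})$ and $b=b^+b^-$.

By the case already treated, $bI$ is entire in $s$ and $\int|bI|\,d\pi$ is locally bounded. Fix $s_0$. The Satake parameters of $\pi_v$ lie in a compact set. Hence there is $c>0$ such that, for each $\pi$, we have $|b|\geqslant c$ on some circle $|s-s_0|=\rho$ with $1\leqslant\rho\leqslant2$. By the maximum principle and the mean value inequality, $\sup_{|s-s_0|\leqslant1}|I(s,\pi)|$ is integrable over those $\pi$ for which $I$ has no pole in $|s-s_0|\leqslant2$. The other $\pi$ comprise finitely many cuspidal representations and finitely many bounded segments of the continuous spectrum. So $M(s)$ converges absolutely and is holomorphic off the lines $\Re s=0,1$.

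Near the unitary axis in $\mu$, the only poles of $E(s,\mu)$ are at $\mu=\chi^{-1}|\cdot|^{j-s}$, $j=0,1$, and at the images of these points under the symmetry $\mu\mapsto\omega\mu^{-1}$. We indent the contour as $s$ crosses a generic point of one of the two lines. The function $M$ on $\Re s>1$ then continues to $0<\Re s<1$ as $M+R_1$, and the function $M$ on $\Re s<0$ continues as $M-R_0$. In the strip put
\[
\Delta(s,W)=Z(s,W)-M(s)-R_1(s)+R_0(s).
\]

Consider a vector in the image of $T^+$. For large $\Re s$, Lemma \ref{decay} shows that $f_s$ decays like a large power of the height, so $Z=M$ there as before. Also $R_0=0$, because $b^+$ vanishes to order at least $4$ along $u=-s$. Hence $\Delta=0$. For a vector in the image of $T^-$ we argue in the same way with $\Re s$ large and negative. The spectral terms are again $I(s,\pi)$, as one sees by applying $T^+$ and dividing by $b^+$. This time $R_1=0$, and again $\Delta=0$.

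Finally, let $\alpha_i$ be the Satake parameters of $\Pi_v$, $\varpi$ a uniformizer and $q$ the size of the residue field. Since $q^{-1/2}<|\alpha_i|<q^{1/2}$, the polynomials $b^\pm(s,\cdot)$ have a common zero of central character $\omega_v$ only if $\alpha_i\alpha_j\omega_v(\varpi)=q^{2s-1}$ for some $i,j$. For any other $s$ the Nullstellensatz gives Hecke operators $T_1,T_2,T_3$ with
\[
1=T^+T_1+T^-T_2+\big(\varpi-\omega_v(\varpi)^{-1}q^{2s-1}\big)T_3 ,
\]
where $\varpi$ acts as a central element. The last bracket annihilates all four terms of $\Delta(s,\cdot)$. Thus $\Delta(s,W)=0$ outside a discrete set, hence identically. As $Z-M$ is holomorphic at $s=\frac12$, this proves b).
\end{proof}

\subsection{A reciprocity formula}
Let $\Pi$ be a generic unitary irreducible representation of $G_{2n}(k)$ and let $0<t<\frac12-\theta(\Pi)$. For $h\in\Hc(\Pi)$ and $\sigma\in\T_n(\omega\omega_\Pi)$ define
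\begin{equation}\label{transform}
\check h(\sigma)=\int_{\T_n(\omega)}h(\pi)K_\Pi(\pi,\sigma)\,d_\omega\pi,\qquad
K_\Pi(\pi,\sigma)=\int_{\T_{n-1}}\frac{\gamma(\frac12+t,\Pi\times\tau)}{\gamma(t,\widetilde\pi\times\tau)\,\gamma(t,\sigma\times\tau)}\,d\tau .
\end{equation}

\begin{theorem}\label{main}
1) The integrals in \eqref{transform} converge absolutely, and $\check h$ does not depend on $t$. The map $h\mapsto\check h$ is a bijection $\Hc(\Pi)\to\Hc(\tPi)$, whose inverse is the same transform for $\tPi$. For each $\omega$ it is an isometry for the norms of $L^2(\T_n(\omega))$ and $L^2(\T_n(\omega\omega_\Pi))$.

2) Let $\Pi$ be an isobaric representation of $G_{2n}(\A)$, and let $\omega,S,h$ be as in \S\ref{secParseval}. If $n=2$, then
\[
\M(\Pi,\omega,h)+\Rs(\Pi,\omega,h)=\M(\tPi,\omega\omega_\Pi,\check h)+\Rs(\tPi,\omega\omega_\Pi,\check h).
\]

3) For any $n\geqslant2$ we have
\[
\M(\Pi,\omega,h)=\M(\tPi,\omega\omega_\Pi,\check h)
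\]
if $\Pi$ is cuspidal or a sum of two cuspidal representations of $G_n$. The same holds for every isobaric $\Pi$ if $h_v=b^+_vb^-_vh^0$ at some unramified place $v\in S$, and $\check h_{v'}$ has the corresponding form for $\tPi$ at some unramified place $v'\in S$.
\end{theorem}

\begin{proof}
In Section \ref{secLocal} we prove that $K_\Pi(\pi,\sigma)$ converges absolutely and grows polynomially (Lemma \ref{kernelbound}), and that $h_{\check W}$ is the transform \eqref{transform} of $h_W$ (Proposition \ref{dual}). Since $\omega_\sigma=\omega_\pi\omega_\Pi$, the integrand of $K_\Pi$ is unchanged when $\psi$ is replaced by $\bpsi$. As duality of vectors is a symmetric relation, the transforms for $\Pi$ and $\tPi$ are inverse to each other. Complex conjugation and the substitution $\tau\mapsto\widetilde\tau$ give $\overline{K_\Pi(\pi,\sigma)}=K_{\tPi}(\sigma,\pi)$. The two transforms are therefore also adjoint to each other, which proves 1).

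By \eqref{symmetry}, the value $Z(\frac12,W)$ formed with $\omega$ equals the value $Z(\frac12,\check W)$ formed with $\omega\omega_\Pi$. Parts 2) and 3) follow by applying Proposition \ref{expansion} to both sides.
\end{proof}

For the triple product take $\Pi=\pi_1\boxtimes\pi_2$ and $\omega=1$. Then $\tPi\simeq\Pi$ and $\omega_\Pi=1$, and we obtain \eqref{intro1} and \eqref{intro2}. If $\pi_1$ is cuspidal and $\pi_2$ is not a quadratic twist of $\pi_1$, then $L(s,\pi_1\times\pi_2\times\chi)$ is entire for all $\chi$. So $\Pi$ has no constituent of degree one, and $\Rs=0$.

We now specialize to the level aspect. Let $\p,\q$ be coprime ideals, prime to $S$. Let $\lambda_\pi(\p)$ be the Dirichlet coefficient of $L(s,\pi)$. Put
\[
\M(\Pi,\omega,h;\q,\p)=\frac1{\mathrm N\q^{(n-1)/2}}\int\lambda_\pi(\p)\,\ell(\pi,\q)\,\frac{L^S(\frac12,\Pi\times\pi)}{L^{S,*}(1,\pi\times\widetilde\pi)}\prod_{v\in S}h_v(\pi_v)\,d\pi .
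\]
Here $\pi$ has central character $\omega$, and its conductor outside $S$ divides $\q$. The weight $\ell(\pi,\q)$ is the product over $v\mid\q$ of the local weights defined in \eqref{ell}. By Proposition \ref{newform}, if this conductor equals $\q$ then
\[
\ell(\pi,\q)=\omega(\q)\prod_{v\mid\q}\varepsilon(\half,\pi_v)^{-n-1}L(1,\pi_v,\Ad)\prod_{i,j}\big(1-\beta_{v,i}\overline{\beta_{v,j}}\,q_v^{-1}\big),
\]
where $L(s,\pi_v)=\prod_i(1-\beta_{v,i}q_v^{-s})^{-1}$. For $n=2$, $\omega=1$ and $\q$ squarefree, this is exactly the Atkin--Lehner eigenvalue $\eta_\pi(\q)$. Adding the primes dividing $\p\q$ to $S$ in Theorem \ref{main} gives the following.

\begin{corollary}\label{levels}
Under the hypotheses of Theorem \ref{main} 3), for all coprime ideals $\p,\q$ prime to $S$,
\[
\M(\Pi,\omega,h;\q,\p)=\M(\tPi,\omega\omega_\Pi,\check h;\p,\q).
\]
For $n=2$ this holds for every isobaric $\Pi$ once the polar terms \eqref{polar} are added.
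\end{corollary}

\section{Local Computations}\label{secLocal}
In this section $k$ is any completion of $F$, $\Pi$ is a generic unitary irreducible representation of $G_{2n}(k)$, and $\delta=\frac12-\theta(\Pi)$. For $x\in G_m$ and a row vector $u\in k^m$ put $g(x,u)=\mat0x1u\in G_n$. For $\tau\in\T_m$ and real $t$ with $|t|<\delta$ define
\begin{equation}\label{H}
H(t,\tau;W)=\omega_\tau(-1)^m\int_{k^m}J_\tau\Big(x\mapsto\Phi_W(g(x,u))|\det x|^{t-1/2}\Big)\bpsi(u_1)\,du .
\end{equation}
Translating $W$ by $I+\sum_{i\leqslant m}a_iE_{i+1,n+1}$ multiplies $\Phi_W(g(x,u))$ by $\psi(a\cdot u)$. As in Lemma \ref{exchange}, the function inside $J_\tau$ therefore decreases rapidly in $u$, with values in $\Cc_m$. We shall express $H$ in terms of $h_W$ for $t>0$, prove a functional equation $t\leftrightarrow-t$, and recover the test function from $H$ for $t<0$.

\subsection{The case $t>0$}

\begin{lemma}\label{gammatransform}
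For $0<t<\delta$ we have $\displaystyle H(t,\tau;W)=\int_{\T_n}\frac{h_W(\pi)}{\gamma(t,\widetilde\pi\times\tau)}\,d\pi$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_W$ and $\Phi'=\int\gamma(t,\widetilde\pi\times\tau)^{-1}\Phi_\pi\,d\pi$. This is a tempered Whittaker function, and the right side of the lemma is $\Phi'(1)$. For $W'\in\W(\tau,\bpsi)$ put
\[
A(u)=\int_{N_m\backslash G_m}\Phi(g(x,u))W'(x)|\det x|^{t-1/2}dx .
\]
Then $\int A(u)\bpsi(u_1)\,du=[\Psi,W']$ for a vector $\Psi\in\W(\widetilde\tau,\psi)$ with $\Psi(1)=\omega_\tau(-1)^mH(t,\tau;W)$.

Insert \eqref{WP} and apply \eqref{FE} to each $\Phi_\pi$, with $(l,l')=(m,1)$. Since $\varrho\,g(x,u)=\mat1u0x$, we get
\[
A(u)=\omega_\tau(-1)^m\int_{N_m\backslash G_m}\psi(ux^{-1}e_1)\,\Phi'(\diag(1,x))W'(x)|\det x|^{t-1/2}dx .
\]
This integral converges absolutely. Integrating first over the fibres of $x\mapsto x^{-1}e_1$ exhibits $A$ as the Fourier transform of an integrable function on $k^m$. Because $t<1$, the tempered bounds show that the fibre integrals converge locally uniformly, so this function is continuous away from $0$. As $A$ is integrable, Fourier inversion at $e_1$ gives
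\[
[\Psi,W']=\omega_\tau(-1)^m\int_{N_{m-1}\backslash G_{m-1}}\Phi'(\diag(1,1,x))W'(\diag(1,x))|\det x|^{t+1/2}dx .
\]
By \S\ref{secBessel}, the left side is $\int(\Psi W')(\diag(1,x))\,dx$, and $W'(\diag(1,x))$ can be any smooth function of compact support modulo $N_{m-1}$. The two continuous functions against which it is integrated are thus equal. At $x=1$ this says that $\Psi(1)=\omega_\tau(-1)^m\Phi'(1)$.
\end{proof}

\subsection{A functional equation}

\begin{lemma}\label{localFE}
For $|t|<\delta$ we have $H(-t,\widetilde\tau;\check W)=\gamma(\half+t,\Pi\times\tau)\,H(t,\tau;W)$, where the left side is formed with $\bpsi$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(\frac12+t,\Pi\times\tau)$. Let $\lambda$ and $\check\lambda$ be the functionals $H(t,\tau;\cdot)$ on $\Pi$ and $H(-t,\widetilde\tau;\cdot)$ on $\tPi$, both without the sign $\omega_\tau(-1)^m$. We show that they are $V$-equivariant and that $\gamma\lambda$ matches $\check\lambda$.

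Besides the basis $e_i,f_j$ of \S\ref{secSym}, we use \S\ref{secRoots} with $(l,l')=(m,n+1)$ and the basis
\[
e'_i=e_{i+1},\qquad f'_1=e_1,\qquad f'_{j+1}=f_j .
\]
Its cells and staircases will be called primed. Let $p$ be the permutation matrix taking this ordered basis to the standard one, and let $\varrho=\mat0{I_{n+1}}{I_m}0$. Define
\begin{align*}
\nu(W)&=J_\tau\big(x\mapsto W(\diag(x,I_{n+1})p)|\det x|^{t-n/2}\big),\\
\nu^*(W)&=J_\tau\big(x\mapsto W(\diag(I_{n+1},x)\varrho p)|\det x|^{t+n/2}\big).
\end{align*}
They are equivariant for the empty and the full primed staircase respectively. Transport $\nu^*$ back to the empty staircase one column at a time. By the variant at the end of \S\ref{secRoots}, each integration converges in $\Cc_m$ and so commutes with $J_\tau$. By \eqref{FE} with $s=\frac12+t$, the result is $\omega_\tau(-1)\gamma\nu$. Let $\nu_0$ and $\nu_0^*$ be the transports of $\nu$ and $\nu^*$ to the primed staircase $D_0=\{j\leqslant i+1\}$. By Lemma \ref{order},
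\begin{equation}\label{step1}
\nu_0^*=\omega_\tau(-1)\,\gamma\,\nu_0 .
\end{equation}

Let $\kappa:G_2\to G_{2n}$ act on each pair $(e_{j+1},f_j)$, $1\leqslant j\leqslant m$, and fix $e_1$ and $f_n$. Put
\[
n_\pm=\kappa\mat1{\pm1}01,\qquad\overline n=\kappa\mat1011,\qquad\varsigma=\kappa\mat0110,\qquad\epsilon=\kappa\mat{-1}001 .
\]
Then $\varsigma n_+=\epsilon\,n_-\overline n$ and $n_-^\sharp=n_+$. Since $\epsilon$ is the element $-I_m$ of $G_m$ in the primed basis, we have $\nu_0\circ\epsilon=\omega_\tau(-1)\nu_0$.

\smallskip
\emph{Comparison of $\lambda$ with $\nu_0$.} The groups $Y_c$ of the first column of primed cells are the $(e_1,e_{i+1})$, and by definition $\lambda(W)=\int\nu(Y(u)W)\bpsi(u_1)\,du$ over their product. So $\lambda$ is the transport of $\nu$ to this column, with the integral over the corner root $(e_1,e_2)$ twisted by $\bpsi$. For primed staircases $D\subset D_0$ this root is never a sum of two roots of $V_D$. Hence the twist only changes the character on $(e_1,e_2)$ from $1$ to $\psi$, and Lemmas \ref{exchange} and \ref{order} remain valid with it. The group attached to the first column is $V\cdot(e_1,f_1)$, so $\lambda$ is $(V,\psi)$-equivariant.

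The unprimed cell $(i,j)$ has the same root subgroups as the primed cell $(i-1,j+1)$. Let $\lambda_1$ be the transport of $\lambda$ to the unprimed staircase $\{i>j\}$. It follows that $\lambda_1$ is the twisted transport of $\nu$ to $D_0$. By Lemma \ref{order} we may add the primed diagonal $\{j=i+1\}$, which begins with the corner cell, last. If $\nu_-$ is the transport of $\nu$ to $\{j\leqslant i\}$, this gives
\[
\lambda_1(W)=\int_{k^m}\nu_-(Y(b)W)\bpsi(b_1)\,db,\qquad\nu_0(W)=\int_{k^m}\nu_-(Y(b)W)\,db .
\]
For this diagonal $X(-1,\dots,-1)=n_-$, and the phase in \eqref{heis2} telescopes to $\bpsi(b_1)$. Therefore
\begin{equation}\label{step2}
\lambda_1=\nu_0\circ n_-,\qquad\text{and likewise}\qquad\check\lambda_1=\check\nu_0\circ n_- ,
\end{equation}
where $\check\nu$ is defined as $\nu$ but with $(\tPi,\bpsi,-t,\widetilde\tau)$.

\smallskip
\emph{Comparison of the two sides.} Both $p^\sharp$ and $\varrho p\varsigma$ take $(e_1,\dots,e_n,f_n,f_1,\dots,f_m)$ to the standard basis, so they are equal. Since $J_{\widetilde\tau}(\Phi^\sharp)=J_\tau(\Phi)$, we get $\check\nu(W^\sharp)=\nu^*(\varsigma W)$. The automorphism $g\mapsto\varsigma g^\sharp\varsigma$ takes the primed group $Y_{(i,j)}$ to $X_{(n-i,n+3-j)}$. This map on cells reverses the order and takes $D_0$ to its complement. Hence $\check\nu_0(W^\sharp)=\nu_0^*(\varsigma W)$. With \eqref{step1} and \eqref{step2} we obtain
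\[
\check\lambda_1(W^\sharp)=\nu_0^*(\varsigma n_+W)=\omega_\tau(-1)\gamma\,\nu_0(\epsilon\,n_-\overline nW)=\gamma\,\lambda_1(\overline nW).
\]
Finally, $\lambda_U$ and $\check\lambda_U$ come from $\lambda_1$ and $\check\lambda_1$ by an absolutely convergent integral over $\prod_j(f_j,e_{j+1})$. This abelian group is stable under $\sharp$ and contains $\overline n$. Hence $\check\lambda_U(W^\sharp)=\gamma\lambda_U(W)$.
\end{proof}

\subsection{Inversion}
Fix $0<t<\delta$. We define $K_\Pi(\pi,\sigma)$ by \eqref{transform} for all $\pi,\sigma\in\T_n$.

\begin{lemma}\label{kernelbound}
The integral $K_\Pi(\pi,\sigma)$ converges absolutely and locally uniformly. If $k$ is archimedean, the integral of the absolute value is $O((C(\pi)C(\sigma))^A)$ for some $A$.
\end{lemma}

\begin{proof}
None of the three factors has a pole. Use Stirling's formula if $k$ is archimedean. If $k$ is $p$-adic, use that $C(\pi\times\tau)\asymp C(\tau)^n$ for $\pi$ of bounded depth, and likewise for $\Pi$. Up to factors of the allowed size, the integrand is bounded by
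\[
C(\tau)^{-2nt}\,C(\tau)^{n(t-1/2)}\,C(\tau)^{n(t-1/2)}=C(\tau)^{-m-1}.
\]
If $k$ is $p$-adic, newvector theory shows that $\{C(\tau)\leqslant R\}$ has Plancherel measure $O(R^m)$. If $k$ is archimedean, the Plancherel density is $O(C(\tau)^{m-1})$, and $C(\tau)^{-2}$ is integrable over the Langlands parameters. In both cases $\int C(\tau)^{-m-1}d\tau<\infty$.
\end{proof}

\begin{proposition}\label{dual}
The function $h_{\check W}$ is the transform \eqref{transform} of $h_W$.
\end{proposition}

\begin{proof}
Let $\Phi=\Phi_{\check W}$ and $\sigma\in\T_n(\omega\omega_\Pi)$. Choose $W'\in\W(\sigma,\psi)$ such that $\xi(x)=W'(\diag(1,x))$ has compact support modulo $N_m$. On the open set $g_{n1}\neq0$ of $N_n\backslash G_n$ we use the coordinates $g=y\,g(x,u)$, $y\in k^\times$, in which $dg=|\det x|^{-1}dx\,du\,d^\times y$. Put $\phi_\varepsilon(y)=\max(0,1-\varepsilon|\log|y||)$. Then
\[
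\int\Phi(g)\phi_\varepsilon(g_{n1})W'(g)\,dg=\iint\phi_\varepsilon(y)\omega_\sigma(y)\int\Phi^{y,u}(x)\,W'(g(x,u))|\det x|^{t-1/2}\,dx\,du\,d^\times y,
\]
where $\Phi^{y,u}(x)=\Phi(y\,g(x,u))|\det x|^{-t-1/2}$. Both $\Phi^{y,u}$ and the function multiplying it are Harish-Chandra Schwartz in $x$. Expand $\Phi^{y,u}$ by \eqref{WP} and apply \eqref{FE} to $\sigma\times\tau$. The $x$-integral becomes
\[
\int_{\T_m}\frac{\omega_\tau(-1)^m}{\gamma(t,\sigma\times\tau)}\int(\Phi^{y,u})_{\widetilde\tau}(x)\,\psi(ux^{-1}e_1)\,\xi(x)|\det x|^{t-1/2}\,dx\,d\tau .
\]
Now $x$ and $y$ range over compact sets and $\Phi^{y,u}$ decreases rapidly in $u$, so we may integrate in any order. Substitute $u\mapsto ux$ and use $g(x'x,ux)=g(x',u)\diag(1,x)$. The powers of $|\det x|$ cancel, and we find
\begin{equation}\label{inv1}
\int\Phi(g)\phi_\varepsilon(g_{n1})W'(g)\,dg=\int_{N_m\backslash G_m}\xi(x)\,I_\varepsilon\big(\diag(1,x)\cdot\check W\big)\,dx,
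\end{equation}
where
\[
I_\varepsilon(\check W)=\int_{k^\times}\phi_\varepsilon(y)\omega_\sigma(y)\int_{\T_m}\frac{H(-t,\widetilde\tau;y\cdot\check W)}{\gamma(t,\sigma\times\tau)}\,d\tau\,d^\times y .
\]
By \eqref{torus} and Lemmas \ref{gammatransform}, \ref{localFE} and \ref{kernelbound},
\[
I_\varepsilon(\check W)=\int_{\T_n}h_W(\pi)K_\Pi(\pi,\sigma)\Big(\int_{k^\times}\phi_\varepsilon(y)(\omega\omega_\pi^{-1})(y)\,d^\times y\Big)d\pi .
\]
The bracket is a Fej\'er kernel in $\omega_\pi$. It is non-negative, has mass one, is supported on the twists of $\omega$ by $|\cdot|^{i\mathbb R}$, and concentrates at $\omega$. On these twists, the integral of $h_WK_\Pi$ with fixed central character is continuous and bounded. Hence, as $\varepsilon\to0$,
\[
I_\varepsilon(\check W)\longrightarrow I_0(\check W):=\int_{\T_n(\omega)}h_W(\pi)K_\Pi(\pi,\sigma)\,d_\omega\pi .
\]

Every vector of $\tPi$ is a dual vector, and $h_W(\pi)$ is a continuous functional of $\check W$, namely the matching one. If $k$ is archimedean, the closed graph theorem shows that $\check W\mapsto h_W$ is continuous into the rapidly decreasing functions. So $I_0$ is continuous, and the $I_\varepsilon$ are uniformly bounded on compact sets of vectors. If $k$ is $p$-adic, only finitely many vectors occur as $x$ ranges over a compact set. In both cases we may let $\varepsilon\to0$ in \eqref{inv1}, which gives
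\[
\int\xi(x)\,\Phi_\sigma(\diag(1,x))\,dx=[\Phi_\sigma,W']=\int\xi(x)\,I_0\big(\diag(1,x)\cdot\check W\big)\,dx .
\]
Since $\xi$ is arbitrary, $h_{\check W}(\sigma)=\Phi_\sigma(1)=I_0(\check W)$.
\end{proof}

\subsection{The transform of a Hecke eigenvalue}
Let $k$ be $p$-adic, with ring of integers $\Oc$, uniformizer $\varpi$ and residue field of size $q$. Let $\Pi$ and $\psi$ be unramified, and let $r\geqslant1$. Let $W_1$ be the translate of the spherical vector of $\tPi$ by $\diag(I_m,\varpi^{-r},I_n)$. By Shintani's formula its test function is $\lambda_\pi(\varpi^r)h^0(\pi)\in\Hc(\tPi)$. We define $\ell(\pi,\varpi^r)$ by writing the transform of this function as
\begin{equation}\label{ell}
q^{-rm/2}\,\ell(\pi,\varpi^r)\,L(\half,\Pi\times\pi)/L(1,\pi\times\widetilde\pi).
\end{equation}

\begin{proposition}\label{newform}
The weight $\ell(\pi,\varpi^r)$ vanishes unless $\omega_\pi$ is unramified and $\pi$ has conductor exponent at most $r$. If the exponent is $r$ and $L(s,\pi)=\prod_i(1-\beta_iq^{-s})^{-1}$, then
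\[
\ell(\pi,\varpi^r)=\omega_\pi(\varpi)^r\,\varepsilon(\half,\pi)^{-n-1}L(1,\pi,\Ad)\prod_{i,j}(1-\beta_i\overline{\beta_j}\,q^{-1}).
\]
\end{proposition}

\begin{proof}
We first find a dual vector. By \eqref{heis}, if a vector is fixed by $X(\mathfrak a)$ for a lattice $\mathfrak a$, the integral over $Y$ may be restricted to the dual lattice. The vector $W_1$ is fixed by $X_c(\Oc)$ and $Y_c(\Oc)$ for the cells with $i<n$, and by $X_c(\varpi^{-r}\Oc)$ and $Y_c(\varpi^r\Oc)$ for the $m$ cells with $i=n$. So $\check\lambda_U(W_1)=q^{-rm}\check\lambda(W_1)$. The vector $W_1^\sharp=\diag(I_n,\varpi^r,I_m)W^0$ is fixed by all the $X_c(\Oc)$, and by the $Y_c(\Oc)$ outside the first column of cells. So $\lambda_U(W_1^\sharp)=\lambda(W_2)$, where
\[
W_2=\int_{\Oc^m}\diag(\mathsf b(y),I_m)W^0\,dy,\qquad\mathsf b(y)=\begin{pmatrix}I_n&0\\(0,y)&\varpi^r\end{pmatrix}\in G_{n+1}.
\]
Thus \eqref{ell} equals $q^{rm}h_{W_2}(\pi)$.

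Next we reduce to $G_{n+1}$. Let $\rho$ be an unramified tempered representation of $G_{n+1}$, with spherical function $W_\rho$. Let $\mathcal L$ be the linear form on symmetric polynomials in its Satake parameters that sends each Schur polynomial $s_\mu(\rho)$ to $s_\mu(\Pi)$. If $g\in G_{n+1}$ has integral last row, Shintani's formula gives $W^0(\diag(g,I_m))=|\det g|^{m/2}\mathcal L(W_\rho(g))$. Hence, for $W'\in\W(\pi,\bpsi)$ and as series in $q^{-s}$,
\begin{gather*}
\int\Phi_{W_2}(g)W'(g)|\det g|^{s-1/2}dg=q^{-rm/2}\mathcal L(\Psi_\rho),\\
\Psi_\rho=\iint W_\rho(\diag(g,1)\mathsf b(y))\,dy\,W'(g)|\det g|^{s-1/2}dg .
\end{gather*}
Apply \eqref{FE} with $(l,l')=(n,1)$. We have
\[
W_\rho(\varrho\diag(g,1)\mathsf b(y))=\psi\big((0,y)g^{-1}e_1\big)W_\rho(\diag(\varpi^r,g)).
\]
Integrate over $y$ and substitute $g\mapsto\varpi^rg^\sharp$. This gives
\[
\omega_\pi(-1)^n\gamma(s,\rho\times\pi)\Psi_\rho=(\omega_\rho\omega_\pi)(\varpi)^rq^{rn(1/2-s)}\int W_\rho^\sharp(\diag(g,1))W'^\sharp(g)|\det g|^{1/2-s}dg,
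\]
where the last row of $g$ is restricted to $(\varpi^r\Oc)^m\times\Oc$. This domain is right invariant under the group $K_0(\varpi^r)$ of matrices in $G_n(\Oc)$ with last row $\equiv(0,\dots,0,*)$ modulo $\varpi^r$. The vanishing assertion follows from newvector theory.

Let $\pi$ have conductor exponent $r$ and unramified central character. Only the component of $W'^\sharp$ along the newvector of $\widetilde\pi$ contributes, so we take $W'^\sharp$ to be this newvector, with $W'(1)=1$. The part of the domain where the last row is imprimitive is invariant under $K_0(\varpi^{r-1})$ and contributes nothing. On $G_m$ the newvector is given by Schur polynomials in the parameters of the $L$-factor \cite{Ma}. By Cauchy's identity the integral equals $\vol(K_0(\varpi^r))L(1-s,\widetilde\rho\times\widetilde\pi)$, and
\[
[\overline{W'},W']=\vol(G_m(\Oc))\prod_{i,j}(1-\beta_i\overline{\beta_j}\,q^{-1})^{-1}.
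\]
Since $\varepsilon(s,\rho\times\pi)=\omega_\rho(\varpi)^r\varepsilon(\frac12,\pi)^{n+1}q^{r(n+1)(1/2-s)}$, we obtain
\[
\Psi_\rho=\omega_\pi(\varpi)^r\varepsilon(\half,\pi)^{-n-1}q^{r(s-1/2)}\vol(K_0(\varpi^r))\,L(s,\rho\times\pi).
\]
By Cauchy's identity again, $\mathcal L$ takes $L(s,\rho\times\pi)$ to $L(s,\Pi\times\pi)$. Finally $h_{W_2}(\pi)$ is the value of $q^{-rm/2}\mathcal L(\Psi_\rho)/[\overline{W'},W']$ at $s=\frac12$, and $\vol(K_0(\varpi^r))=q^{-rm}(1-q^{-1})\vol(G_m(\Oc))$. Comparison with \eqref{ell} gives the formula.
\end{proof}

\end{document}
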